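\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\bL}{\mathbb L}
\newcommand{\bM}{\mathbb M}
\newcommand{\bn}{\mathbf n}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\title{Superdiffusion of Spin and Charge in the Hubbard Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the one dimensional Hubbard model at infinite temperature has
dynamical exponent $3/2$, for every nonzero interaction. The second moment of
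the spin correlation function grows like $t^{4/3+o(1)}$ at zero magnetization
and any filling. The same holds for the charge at half filling and any
magnetization. In particular the Drude weights vanish and the diffusion
constants are infinite. The proof solves a commutator equation for the current,
up to a small remainder, by means of unitary evolutions obtained by attaching a
large spin to Shastry's Lax operator. It does not use the Bethe ansatz.
\end{abstract}

\section{Introduction and Motivation}

The Hubbard chain describes electrons that hop on a line and interact when two
of them share a site. A basic question is how fast a small local excess of
charge, or of spin, spreads through a hot chain. If its width at time $t$ is of
order $t^{1/z}$, one calls $z$ the dynamical exponent. Free electrons have $z=1$
and ordinary diffusion has $z=2$.

The chain is integrable \cite{lw,shastry}, and the usual expectation for an
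integrable system is $z=1$: its quasi-particles do not decay, so whatever they
carry travels at a finite speed. For the charge away from half filling this is
correct \cite{znp}. At half filling the quasi-particles are neutral on average
and the argument gives nothing. Both $z=1$ \cite{fk} and $z=2$ \cite{pz} have
been proposed there.

The present belief is that $z=3/2$ \cite{fava,moca}. The heuristic explanation
was found by Gopalakrishnan and Vasseur \cite{gv} for the Heisenberg chain.
There are bound states of every size $d$. The thermal fluctuation of the spin
reaches $d$ on a length $d^2$, and a bound state of size $d$ moves with speed of
order $1/d$. It therefore needs a time $d^3$ to cover the length $d^2$. This
reasoning rests on generalized hydrodynamics. We shall derive the exponent, at
infinite temperature, from the microscopic equations of motion.

Our starting point is an idea from adiabatic theory. Avron and Elgart \cite{ae}
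removed the gap condition from the adiabatic theorem by giving up the exact
solution of a commutator equation. They wrote the operator that drives
transitions as $[H,X]+Y$ and accepted a large $X$ in return for a small $Y$. A
long time then makes up for the size of $X$. We write the current in the same
way. The exponent is decided by how large $X$ must be for a given $Y$. We find
$X$ of size $d^2$ and $Y$ of size $1/d$, up to subpolynomial factors, and the
two balance at time $d^3$.

In \cite{ae} the remainder is made small by a cutoff function of $H$. Here that
would be circular, since the low frequency behavior of the current is the very
thing we want to know. We use instead functions of other evolutions, which
commute with the Hubbard dynamics and are easier to control. Each is produced by
a large spin, the \emph{carrier}, that passes once through the chain.

\section{Formulation of the Problem and the Main Result}

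Let $c_x=(c_{x\up},c_{x\dn})$, $x\in\mathbb Z$, be fermion annihilation
operators, with occupation numbers $n_{x\up},n_{x\dn}$ and
$n_x=n_{x\up}+n_{x\dn}$. The Hamiltonian is
\begin{equation}\label{hubbard}
H=-\sum_x\big(c_x^\dagger c_{x+1}+c_{x+1}^\dagger c_x\big)
+U\sum_x\big(n_{x\up}-\tfrac12\big)\big(n_{x\dn}-\tfrac12\big),
\end{equation}
and $A(t)$ is the Heisenberg evolution of $A$. Fix $\mu\in\mathbb R$. We consider
a density $q_x$ and an invariant product state $\omega$, of one of two kinds.
\begin{itemize}
\item \emph{Spin:} $q_x=n_{x\up}-n_{x\dn}$, and the one-site density matrix is
proportional to $e^{\mu n_x}$.
\item \emph{Charge:} $q_x=n_x-1$, and the one-site density matrix is
proportional to $e^{\mu(n_{x\up}-n_{x\dn})}$.
\end{itemize}
The correlation function
$\cC(x,t)=\omega\big(q_x(t)\,q_0\big)/\omega(q_0^2)$ is real, decays
exponentially in $x$ at fixed $t$, and has sum one over $x$.

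\begin{theorem}\label{main}
Let $U\neq0$ and $\mu\in\mathbb R$, and consider either case. There is a
constant $K$ such that, with $\cE=\exp\big(K\sqrt{\log t\,\log\log t}\big)$, for
all large $t$ the quantities
\begin{equation}\label{moments}
t^{-4/3}\sum_x x^2\,\cC(x,t),\qquad t^{-2/3}\sum_x|x|\,\cC(x,t)
\end{equation}
lie between $1/\cE$ and $\cE$. So does
\begin{equation}\label{structure}
k^{-2}\,t^{-4/3}\Big(1-\sum_x\cos(kx)\,\cC(x,t)\Big),
\qquad 0<|k|\le t^{-2/3}/\cE .
\end{equation}
Moreover, the first quantity in Eq.~(\ref{moments}) does not tend to zero.
\end{theorem}

Let $j_x$ be the current of $q$ across the bond $(x,x+1)$. The conductivity
measure $\Sigma$ is defined by
$\sum_x\omega\big(j_x(t)j_0\big)=\int e^{i\lambda t}\,d\Sigma(\lambda)$. Its atom
at zero is the Drude weight.

\begin{corollary}\label{cond}
$\Sigma([-\lambda,\lambda])=\lambda^{2/3+o(1)}$ as $\lambda\downarrow0$. In
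particular the Drude weight vanishes.
\end{corollary}

\begin{remark}
The sum $\sum_x|x|\,\cC(x,t)$ is proportional to the variance of the spin, or
charge, that crosses one bond in time $t$. This variance is therefore
$t^{2/3+o(1)}$.
\end{remark}

\begin{remark}
The theorem determines the exponent. It does not determine an amplitude or a
scaling function, and it makes no claim at finite temperature. The constants
depend on $U$ and $\mu$, as they must, since at $U=0$ transport is ballistic.
\end{remark}

\begin{remark}
The substitution $c_{x\dn}\to(-1)^xc_{x\dn}^\dagger$ exchanges the two cases and
changes the sign of $U$. From now on we treat the spin.
\end{remark}

\subsection{The Results of Prosen and of Doyon}
The closest rigorous result that we know for the Hubbard chain is due to Prosen
\cite{prosen}. From an operator of quadratic size, which commutes with $H$ up to
boundary terms, he obtained a positive lower bound on the high temperature
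diffusion constant. This is a lower bound of diffusive order, and it leaves open
every exponent between $1$ and $2$. Doyon \cite{doyon} showed how charges of
this kind lead to $z\le3/2$ in general one dimensional systems, under an
assumption on the clustering of dynamical three point functions. Our lower bound
also pairs the current with a slowly varying observable. An exact commutator
identity takes the place of the clustering assumption. We know of no earlier
upper bound for the Hubbard chain with a power of $t$ smaller than the ballistic
one.

\section{A Panorama of Transport in the Hubbard Chain}

We recall the earlier work on which the conjecture rests, and the sources of our
construction. See \cite{review,bgi} for reviews.

\subsection{The Drude Weight}
Zotos, Naef and Prelov\v sek \cite{znp} bounded the Drude weight from below by
the overlap of the current with conserved charges. Their bound vanishes at half
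filling. There Fujimoto and Kawakami \cite{fk} computed a nonzero value from the
thermodynamic Bethe ansatz. Later calculations \cite{idn,cnp} gave zero. All
three use the description of the spectrum by Bethe strings.

\subsection{Superdiffusion}
The exponent $3/2$ was first seen in simulations of the Heisenberg chain
\cite{znidaric,lzp}. Ilievski, De Nardis, Medenjak and Prosen \cite{idmp}
evaluated the bound of \cite{mkp} within generalized hydrodynamics and found
that the diffusion constants of the Hubbard chain diverge. They left the
exponent open. It was predicted to be $3/2$ in \cite{fava} and observed
numerically, at infinite temperature, in \cite{moca}. For recent theoretical
work on superdiffusion in integrable chains see \cite{kud}.

\subsection{Transfer Matrices and Carriers}
Shastry \cite{shastry} built a Lax operator for the Hubbard chain from free
hopping and an on-site factor. Our gate has the same form, and its on-site
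factor is the higher spin Lax operator of the Heisenberg chain \cite{krs}. For a
carrier of spin zero it is a unitary version of Shastry's. Lax operators for the
Hubbard chain with larger auxiliary spaces appear in \cite{beisert,bln,pp}. We
expect ours to be equivalent to the bound state operators of
\cite{beisert,bln}, but we do not use this, and we prove every property that we
need. Higher spin auxiliary spaces give the quasilocal charges of the Heisenberg
chain \cite{imp}. The notion of a carrier comes from the box and ball system
\cite{tm}. Lemma~\ref{forget} below is a quantitative form of asymptotic
completeness in the sense of K\"ummerer and Maassen \cite{km}. The study of one
integrable flow through others that commute with it is central to \cite{kv}.

\section{Superdiffusion and a Commutator Equation}\label{sec4}

In this section we prove the upper bound. The proofs of three lemmas are
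postponed to Sect.~\ref{fine}. Constants $c,C>0$ depend only on $U$ and $\mu$.

Put $\sigma_x^a=c_x^\dagger\tau^ac_x$, where $\tau^a$ are the Pauli matrices.
Let $P_x$ project on the singly occupied states of site $x$, and let
$\nu=\omega(P_0)\in(0,\frac12]$. The substitution $c_x\to(-i)^xc_x$ leaves the
densities alone and turns $H$, up to a constant, into
\[
H=\sum_xe_x,\qquad e_x=h_x-\tfrac U2P_{x+1},\qquad
h_x=i\big(c_x^\dagger c_{x+1}-c_{x+1}^\dagger c_x\big).
\]
With $\delta=i[H,\cdot\,]$,
\[
\delta\sigma^3_x=j_{x-1}-j_x,\qquad
j_x=-\big(c_x^\dagger\tau^3c_{x+1}+c_{x+1}^\dagger\tau^3c_x\big).
\]
We write $j=j_0$ and $J(t)=\int_0^tj(s)\,ds$. By the Jordan--Wigner
transformation the chain is a tensor product of spaces $\mathbb C^4$, and $h_x$
acts on two neighboring factors. An observable is \emph{even} or \emph{odd at
$x$} if it commutes or anticommutes with $(-1)^{n_x}$. Both $h_x$ and $j_x$ are
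odd at $x$ and at $x+1$.

Let $\cH$ be the completion of the local observables for
$\langle A,B\rangle=\omega(A^*B)$. We write $\|\cdot\|$ for its norm and
$\|\cdot\|_\infty$ for the operator norm of an observable. The space $\cH$ is a
tensor product over sites, and averaging over some of the factors is an
orthogonal projection. Let $1-\pi_x$ be the average over site $x$, and $E_I$ the
average over all factors other than the sites in $I$. The joint eigenspaces of
the $\pi_x$ decompose $\cH$ according to the \emph{support} $\{x:\pi_x=1\}$. If
$G$ conserves the particle number, it commutes with the density matrix. Then
left and right multiplication by $G$ have norm at most $\|G\|_\infty$, and $G$
may be moved cyclically under an average over the factors on which it acts. If
$G$ is also unitary, so is the map $\hat G:A\mapsto GAG^*$.

The shift $\Theta$ and the evolution $e^{t\delta}$ are commuting unitaries on
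$\cH$. Local observables are analytic vectors for $\delta$, hence a core, and
the Lieb--Robinson bound holds \cite[Sect.~6.2]{br}. For finitely supported
$f$ put
\[
A[f]=\sum_xf(x)\,\Theta^xA,\qquad \|A\|_*=\sup_{\|f\|_2=1}\|A[f]\| .
\]
A contraction of $\cH$ that commutes with $\Theta$ is a contraction for
$\|\cdot\|_*$. If $\omega(A)=0$ and $A$ lives on $w$ consecutive sites, then its
translates by multiples of $w$ are orthogonal, so that
\begin{equation}\label{bessel}
\|A\|_*\le\sqrt w\,\|A\| .
\end{equation}
The continuity equation reads
$(e^{t\delta}-1)\sigma_0^3=(\Theta^{-1}-1)J(t)$, and it gives
\begin{equation}\label{mk}
m(k,t):=\sum_xe^{ikx}\langle J(t),\Theta^xJ(t)\rangle
=\nu\sum_x\frac{1-\cos kx}{1-\cos k}\,\cC(x,t).
\end{equation}
It also gives $(1-\cos k)\,m(k,t)\le2\nu$. By definition,
$0\le m(k,t)\le\|J(t)\|_*^2$.

The basic lemma is the analog of Lemma 1 in \cite{ae}.

\begin{lemma}\label{basic}
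If $j=\delta X+Y$, then $\|J(t)\|_*\le2\|X\|_*+t\,\|Y\|_*$.
\end{lemma}
\begin{proof}
$J(t)=(e^{t\delta}-1)X+\int_0^te^{s\delta}Y\,ds$.
\end{proof}

\subsection{The Carrier}
Let $V=\mathbb C^d$ carry the irreducible spin operators $\mathbf S$, of spin
$(d-1)/2$. Its state is the normalized trace. Under rotations
$\mathrm{End}\,V$ splits into the spins $\ell=0,\dots,d-1$, each occurring once.
Let $\Lambda$ be the operator on $\mathrm{End}\,V$ with eigenvalue $\ell$ on
spin $\ell$. Define
\[
\Gamma_x=\frac1d\big(P_x+2\,\mathbf S\cdot\sigma_x\big),\qquad
W_x=1-P_x+\frac{P_x+i\Gamma_x}{\sqrt2},\qquad
F_x=e^{-i\alpha h_x},\qquad R_x=F_xW_x ,
\]
where $\alpha\in(-\frac\pi2,\frac\pi2)$ is the solution of
\begin{equation}\label{curve}
\frac{\cos^2\alpha}{\sin\alpha}=\frac{Ud}{\sqrt2}.
\end{equation}
Thus $\alpha\sim\sqrt2/(Ud)$ for large $d$. Since $\Gamma_x^2=P_x$, the gates
are unitary. They conserve the particle number and the total spin, that of the
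carrier included. The gate $W_x$ is even at every site.

\begin{lemma}\label{suth}
Let $\kappa_x=\frac U2P_x-\sqrt2\sin\alpha\,\Gamma_x$,
$\ b_x=\cos\alpha\,W_{x+1}^*h_xW_{x+1}-\kappa_{x+1}$ and $M_x=b_xR_x$. Then
\begin{equation}\label{sutherland}
e_0R_1R_0-R_1R_0e_1=R_1M_0-M_1R_0 .
\end{equation}
\end{lemma}
\begin{proof}
We must show that $R_1^*e_0R_1-R_0e_1R_0^*=b_0-R_1^*b_1R_1$. We have
\[
F_1^*c_1F_1=\cos\alpha\,c_1+\sin\alpha\,c_2,\qquad
F_0c_1F_0^*=\cos\alpha\,c_1+\sin\alpha\,c_0 .
\]
So the hopping between sites $0$ and $2$ cancels, and
$R_1^*h_0R_1-R_0h_1R_0^*=\cos\alpha\,(W_1^*h_0W_1-h_1)$. After conjugation with
$W_1$ the claim becomes
\[
F_1^*\big(\cos\alpha\,W_2^*h_1W_2-\kappa_2-\tfrac U2P_1\big)F_1
=\cos\alpha\,W_1h_1W_1^*-\kappa_1-\tfrac U2P_2 .
\]
Since $h_1$ is odd at both of its sites,
\[
\sqrt2\,W_2^*h_1W_2=h_1+i[h_1,\Gamma_2],\qquad
\sqrt2\,W_1h_1W_1^*=h_1-i[h_1,\Gamma_1].
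\]
In this proof write $A(\beta)=e^{i\beta h_1}Ae^{-i\beta h_1}$, with a prime for
$d/d\beta$. The claim is now
\begin{equation}\label{twosite}
\frac{\cos\alpha}{\sqrt2}\big(\Gamma_2'(\alpha)+\Gamma_1'(0)\big)
-\frac U2\big(P_1(\alpha)-P_2\big)=\kappa_2(\alpha)-\kappa_1 .
\end{equation}

As functions of $\beta$, the operators $\sigma_1+\sigma_2$, $n_{1\up}+n_{2\up}$
and $n_{1\dn}+n_{2\dn}$ are constant, and the corresponding differences
oscillate with frequency $2$. Also $P=\frac12-2(n_\up-\frac12)(n_\dn-\frac12)$.
Hence $\Gamma_-=\Gamma_1-\Gamma_2$ has the single frequency $2$, and
$\Gamma_+=\Gamma_1+\Gamma_2$ has the frequencies $0$ and $4$. Therefore
\[
\Gamma_-'(0)-\Gamma_-'(\alpha)=2\tan\alpha\,\big(\Gamma_-(\alpha)+\Gamma_-\big),
\qquad
\Gamma_+'(0)+\Gamma_+'(\alpha)=4\cot2\alpha\,\big(\Gamma_+(\alpha)-\Gamma_+\big).
\]
Add these identities, and use that $\Gamma_+-(P_1+P_2)/d$ is constant. We get
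\[
\Gamma_2'(\alpha)+\Gamma_1'(0)=-2\tan\alpha\,\big(\Gamma_2(\alpha)-\Gamma_1\big)
+\frac{\cot\alpha}d\big(P_1(\alpha)+P_2(\alpha)-P_1-P_2\big).
\]
With Eq.~(\ref{curve}) this is Eq.~(\ref{twosite}).
\end{proof}

Sending the carrier through the chain from left to right defines
\begin{equation}\label{Phi}
\Phi_dA=\lim_{a\to-\infty,\ b\to\infty}\hat R_b\cdots\hat R_a\,A .
\end{equation}
We take $d$ larger than a constant $d_*(U,\mu)$ throughout, and often drop it
from the notation. The first of the postponed lemmas says that the limit exists,
and that the carrier forgets what it has seen after about $d^2$ sites.

\begin{lemma}\label{forget}
Let $X$ be a local observable of the carrier and of the sites $\le b$. Then the
vectors $\hat W_{b+m}\hat F_{b+m-1}\cdots\hat W_{b+1}\hat F_b\,X$ converge, as
$m\to\infty$, to a vector $X_\infty\in\cH$, and
\begin{equation}\label{tail0}
\|(1-E_{\le b+m})X_\infty\|^2\le Ce^{-cm/d^2}\langle X,(\Lambda+1)X\rangle .
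\end{equation}
The limit (\ref{Phi}) exists for all $A\in\cH$ and defines a unitary operator
that commutes with $\Theta$. If $A$ lives on an interval $I$ and $m\ge1$, then
\begin{equation}\label{tail}
\|(1-E_{I+[-m,m]})\Phi^{\pm1}A\|\le C\sqrt d\,e^{-cm/d^2}\|A\| .
\end{equation}
\end{lemma}

\begin{lemma}\label{commute}
The operators $\Phi_d$ commute with $e^{t\delta}$ and with each other.
\end{lemma}

Let $\Pi_w$ project on the components whose support has diameter at most $w$.
The last postponed lemma says that after several passages little of the current
is left in such components.

\begin{lemma}\label{short}
There is a constant $C_1$ such that, if $2\le p\le n$ and
$d^2\ge C_1p^8(w+2n+2)$, then
\[
\|\Pi_w\Phi_d^nj\|\le Cn^4d^{-2}+Cd^2\,2^{-p}.
\]
\end{lemma}

\subsection{Solving the Commutator Equation}
One carrier already gives a solution, though not yet a small remainder. Put
\begin{equation}\label{g}
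g_d=\lim_{b\to\infty}\hat R_b\cdots\hat R_0\,(2S^3+\sigma_0^3)-\sigma_0^3 .
\end{equation}

\begin{lemma}\label{one}
The vector $g_d$ is in the domain of $\delta$, and
\begin{equation}\label{commutator}
j=\delta g_d+\Phi_dj,\qquad\|g_d\|_*\le Cd^2 .
\end{equation}
\end{lemma}
\begin{proof}
The gate $R_0$ commutes with $2S^3+\sigma_0^3+\sigma_1^3$. Apply all the gates
$R_x$, $x\ge0$, to this observable. The result is
$g+\sigma_0^3+\Phi\sigma_1^3=\Theta g+\sigma_1^3+\sigma_0^3$, that is,
\[
(1-\Phi)\sigma_0^3=(\Theta^{-1}-1)g .
\]
Compare this with the continuity equation. By Lemma~\ref{commute}, the vector
$(1-\Phi)J(t)-(e^{t\delta}-1)g$ is invariant under $\Theta$. It has mean zero,
so it vanishes. Divide by $t$ and let $t\to0$.

The vector $g$ lives on $[0,\infty)$, has mean zero and has norm at most $Cd$.
By Eq.~(\ref{tail0}), $\|(1-E_{\le m})g\|\le Cd\,e^{-cm/d^2}$. Split $g$ at the
multiples of $d^2$ and apply Eq.~(\ref{bessel}) to each piece.
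\end{proof}

To make the remainder small we average over powers of $\Phi_d$, and repeat this
on a sequence of scales.

\begin{proposition}\label{upper}
There is a constant $K_0$ such that, with
$\cE_0=\exp\big(K_0\sqrt{\log t\,\log\log t}\big)$, for all large $t$ the
equation $j=\delta X+Y$ has a solution with
\[
\|X\|_*\le t^{2/3}\cE_0,\qquad\|Y\|_*\le t^{-1/3}\cE_0 .
\]
\end{proposition}
\begin{proof}
Let
\[
p=\lceil\log^2t\rceil,\qquad
Q=\big\lceil\exp\sqrt{\log t\,\log\log t}\,\big\rceil,\qquad
N=\lfloor Q^2/p^{10}\rfloor,\qquad d_k=Q^k,
\]
and let $\bar k$ be the first integer with $d_{\bar k}\ge t^{1/3}$. For large
$t$ we have $N\ge p$ and $Q\ge d_*$. Put
\[
A_k=\frac1N\sum_{n=0}^{N-1}\Phi_{d_k}^n,\qquad G_k=A_k\cdots A_1,\qquad G_0=1,
\qquad Y=G_{\bar k}j .
\]
We have $1-A_k=B_k(1-\Phi_{d_k})$, where $B_k$ is a polynomial in $\Phi_{d_k}$
of norm at most $N$. By Lemmas~\ref{commute} and \ref{one}, $j-Y=\delta X$ with
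\[
X=\sum_{k=1}^{\bar k}G_{k-1}B_k\,g_{d_k},\qquad
\|X\|_*\le CNd_{\bar k}^2\le CQ^4t^{2/3}.
\]

It remains to bound $y_k=\|G_kj\|_*$. We first dispose of the tails. Let $G$ be
a convex combination of products $\prod_i\Phi_{D_i}^{\pm1}$, each satisfying
$1+p\sum_iD_i^2\le r$, where $r\le t$. Apply Eq.~(\ref{tail}) to each factor,
with $mpD_i^2$ in place of $m$. This gives
$\|(1-E_{[-mr,mr]})Gj\|\le Ct^2e^{-cmp}$ for all $m\ge1$. Summing
Eq.~(\ref{bessel}) over $m$,
\begin{equation}\label{range}
\|(1-E_{[-r,r]})Gj\|_*\le t^{-2}.
\end{equation}

Fix $0\le k<\bar k$ and $p\le n<N$, and write $d=d_{k+1}$, $\Phi=\Phi_d$. Let
$Z=G_k^*G_kj$, so that $\|Z\|_*\le y_k$. Eq.~(\ref{range}) applies to $Z$ with
$r=5Npd_k^2$. Hence $\|(1-\Pi_w)Z\|_*\le t^{-2}$ for $w=2r$. Since
\[
w+2n+2\le13Npd_k^2\le13\,d^2/p^9,
\]
Lemma~\ref{short} gives $\|\Pi_w\Phi^nj\|\le CN^4d^{-2}$. The projection $\Pi_w$
commutes with $\Theta$ and with every $E_I$. So Eq.~(\ref{bessel}), and
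Eq.~(\ref{range}) with $r=2Npd^2$, give
\[
\|\Pi_w\Phi^nj\|_*\le CN^5/d .
\]
Because $\Phi$ commutes with $G_k$, we obtain for $\|f\|_2=1$
\[
\big|\big\langle(G_kj)[f],\Phi^n(G_kj)[f]\big\rangle\big|
=\big|\big\langle Z[f],(\Phi^nj)[f]\big\rangle\big|
\le Cy_kN^5/d+Ct^{-2}.
\]
Now expand $\|A_{k+1}(G_kj)[f]\|^2$ as a double sum. At most $2pN$ pairs of
powers differ by less than $p$. Therefore
\[
y_{k+1}^2\le\frac{2p}N\,y_k^2+\frac{Cy_kN^5}{d_{k+1}}+Ct^{-2}
\le\frac{3p}N\,y_k^2+\frac{CN^{11}}{d_{k+1}^2}.
\]
The numbers $u_k=d_k^2y_k^2$ thus satisfy $u_{k+1}\le6p^{11}u_k+CQ^{22}$, and
$u_0\le C$. So $u_{\bar k}\le CQ^{22}(6p^{11})^{\bar k}$. Since
$\bar k\le1+\sqrt{\log t/\log\log t}$, this is the required bound on $Y$.
\end{proof}

By Lemma~\ref{basic}, and the trivial bound $\|J(s)\|_*\le Cs$ for bounded $s$,
we have after increasing $K_0$
\begin{equation}\label{up}
\|J(s)\|_*\le s^{2/3}\,\cE_0(t),\qquad0<s\le t,\quad t\text{ large}.
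\end{equation}

The mechanism is the following. On distances much shorter than $d^2$ the carrier
acts as a rotation of all spins about a random axis. The current is a vector, so
successive passages decorrelate it. An average over $N$ passages divides its
squared norm by about $N$ and spreads it over about $N$ times the length. The
next carrier can start from that length. The squared norm of the remainder thus
stays inversely proportional to its range, and this is the relation behind
$z=3/2$.

\section{Fine Print}\label{fine}

We now prove Lemmas~\ref{forget}, \ref{commute} and \ref{short}.

\subsection{One Collision}
On $\mathrm{End}\,V$ let $\mathbf S_lB=\mathbf SB$ and
$\mathbf S_rB=-B\mathbf S$. These are commuting spins. Put
$\mathbf K=\mathbf S_l+\mathbf S_r$ and $\mathbf D=\mathbf S_l-\mathbf S_r$.
Then
\[
\mathbf K^2=\Lambda(\Lambda+1),\qquad\mathbf K\cdot\mathbf D=0,\qquad
\mathbf D^2=d^2-1-\mathbf K^2,\qquad
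[\mathbf K^2,\mathbf D]=4i\,\mathbf S_l\times\mathbf S_r .
\]
By the Wigner--Eckart theorem $\mathbf D=\mathbf D_++\mathbf D_-$, where
$\mathbf D_\pm$ changes $\ell$ by $\pm1$. For $B$ of spin $\ell$ we have
$\sum_a\|D^a_\pm B\|^2=\gamma_\ell^\pm\|B\|^2$, with
\[
\gamma_\ell^+=\frac{\ell+1}{2\ell+1}\big(d^2-(\ell+1)^2\big),\qquad
\gamma_\ell^-=\frac{\ell}{2\ell+1}\big(d^2-\ell^2\big).
\]
Indeed, these numbers are determined by $\gamma_0^-=0$, by the value of
$\mathbf D^2$, and by the relation
$(2\ell+1)\gamma_\ell^+=(2\ell+3)\gamma_{\ell+1}^-$, which follows from the
self-adjointness of $\mathbf D$.

On the range of $P$ we have $\hat WB=\frac12(B+i[\Gamma,B]+\Gamma B\Gamma)$ and
\[
d^2\,\Gamma B\Gamma=(d^2-2\mathbf K^2)B
+\sum_a\big(2D^a-[\mathbf K^2,D^a]\big)B\ \sigma^a .
\]
Hence, for $B$ of spin $\ell$,
\[
\hat WB=B-\frac{\ell(\ell+1)}{d^2}BP+\sum_a\Big(\frac idK^a
-\frac{\ell}{d^2}D_+^a+\frac{\ell+1}{d^2}D_-^a\Big)B\ \sigma^a .
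\]
Recall that $\omega(\sigma^a)=0$ and $\omega(\sigma^a\sigma^b)=\nu\delta_{ab}$.
We conclude that, on vectors $X$ with $\pi X=0$ at the site of the collision,
\begin{equation}\label{small}
(1-\pi)\hat WX=\Big(1-\frac{\nu\Lambda(\Lambda+1)}{d^2}\Big)X,\qquad
\|(\hat W-1)X\|\le\frac Cd\|\Lambda X\| .
\end{equation}
The mean change of $\Lambda$ from the value $\ell$ is
\[
\frac{\nu}{d^4}\big(\ell^2\gamma_\ell^+-(\ell+1)^2\gamma_\ell^-\big)
=-\nu\,\frac{\ell(\ell+1)}{2\ell+1}\,\frac{d^2+\ell(\ell+1)}{d^4}.
\]
The operator $\Delta=\hat W^*\Lambda\hat W-\Lambda$ is rotation invariant, so
its compression to $\pi=0$ is a function of $\Lambda$. Thus, for the same $X$,
\begin{equation}\label{drift}
\langle X,\Delta X\rangle\le-\frac\nu{2d^2}\langle X,\Lambda X\rangle .
\end{equation}
Eqs.~(\ref{small}) and (\ref{drift}) hold also for $W^*$, since only the sign of
the term $K^a$ changes.

\subsection{The Carrier Forgets}
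\begin{proof}[Proof of Lemma~\ref{forget}]
Let $X_b=X$ and $X_{x+1}=\hat W_{x+1}\hat F_xX_x$. Put
\[
l_x=\langle X_x,\Lambda X_x\rangle,\qquad a_x=\|\pi_xX_x\|^2 .
\]
Write $\hat F_xX_x=X^0+X^e+X^o$, where the terms are respectively trivial,
nontrivial and even, and odd at the site $x+1$. The map $\hat F_x$ fixes
$(1-\pi_x)X_x$, and its term of first order in $\alpha$ produces a vector that
is odd at $x+1$. Hence
\[
\|X^o\|\le C\sqrt{a_x}/d,\qquad\|X^e\|\le C\sqrt{a_x}/d^2 .
\]
Since $\hat F_x$ commutes with $\Lambda$, and $\Lambda\le d$,
\[
l_x-Ca_x/d\le\langle X^0,\Lambda X^0\rangle\le l_x .
\]
The gate $W$ is affine in $\mathbf S$, so $\hat W$ changes $\ell$ by at most
$2$, and $\|\Delta\|\le6$. The operator $\Delta$ preserves parity at the site of
the collision. It annihilates vectors that are trivial on that site and on the
carrier, so $\|\Delta X^0\|\le6\sqrt{l_x}$. With Eq.~(\ref{drift}),
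\[
l_{x+1}\le l_x-\frac\nu{2d^2}\,l_x+\frac C{d^2}\big(\sqrt{l_xa_x}+a_x\big)
\le\Big(1-\frac\nu{4d^2}\Big)l_x+\frac C{d^2}\,a_x .
\]
By Eq.~(\ref{small}),
\[
a_{x+1}\le Cl_x/d+Ca_x/d^2 .
\]
For large $d$ it follows that $l_x+d^{-3/2}a_x$ shrinks by a factor
$1-\nu/(8d^2)$ at each step, and that it bounds $c\,(l_{x+1}+a_{x+1})$. So
\[
l_{b+m}+a_{b+m}\le Ce^{-cm/d^2}\langle X,(\Lambda+1)X\rangle .
\]
The average of $X_x$ over the carrier and the site $x$ is fixed by all later
gates. It lies within $\sqrt{l_x+a_x}$ of $X_x$, and hence of all later
iterates. This proves the convergence and Eq.~(\ref{tail0}).

If $A$ lives on $[a,b]$, the gates $R_x$ with $x<a-1$ act trivially on it. So
Eq.~(\ref{Phi}) defines an isometry on local observables, and by density on
$\cH$. It satisfies Eq.~(\ref{tail}), because $\Lambda+1\le d$. The inverse
circuits are mirror images of the original ones, with adjoint gates. The same
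proof shows that they converge to an isometry, which is $\Phi^*$. Hence $\Phi$
is unitary.
\end{proof}

\subsection{The Evolutions Commute}
\begin{proof}[Proof of Lemma~\ref{commute}]
Let $\cU=R_b\cdots R_a$. Summing the translates of Eq.~(\ref{sutherland}) gives
\[
\Big(\sum_{x=a}^{b-1}e_x+b_b\Big)\,\cU
=\cU\,\Big(\sum_{x=a+1}^be_x+R_a^*b_aR_a\Big).
\]
Both brackets are self-adjoint and conserve the particle number. On observables
of the chain that live far from $a$ and $b$, their commutators agree with that
of $H$. Hence $\langle B,\Phi\,\delta A\rangle=-\langle\delta B,\Phi A\rangle$
for all local $A,B$. Since these form a core, $\Phi$ commutes with
$e^{t\delta}$.

For the second assertion we pass to a ring. The carrier enters $R_x$ together
with site $x$ and leaves it together with site $x+1$. Put
$\cV=V\otimes\mathbb C^4$, and identify the outgoing site $x$ with the incoming
site $x+1$. Then $R_x$ becomes a unitary $\bL_{x+1}$ on $\cV$ and one site, and
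$M_x$ becomes an operator $\bM_{x+1}$. The circuit $\bL_b\cdots\bL_a$ induces
$\Theta\Phi$, and Eq.~(\ref{sutherland}) reads
\begin{equation}\label{lax}
[e_x,\bL_{x+1}\bL_x]=\bL_{x+1}\bM_x-\bM_{x+1}\bL_x .
\end{equation}
Let $v=e^{i(\phi_\up n_\up+\phi_\dn n_\dn)}$ on $\mathbb C^4$ and
$\tilde v=e^{i(\phi_\up-\phi_\dn)S^3}\otimes v$ on $\cV$. Both $\bL$ and $\bM$
commute with $\tilde v\otimes v$. On a ring of $L$ sites define
\[
T_d=\mathrm{Tr}_{\cV}\big(\tilde v\,\bL_L\cdots\bL_1\big),\qquad
H_\phi=e_1+\dots+e_{L-1}+v_1e_Lv_1^*,
\]
where $e_L$ acts on the sites $L$ and $1$. We have
$\bL_1\tilde v=\tilde v\,v_1\bL_1v_1^*$, and likewise for $\bM_1$. So
Eq.~(\ref{lax}) telescopes around the ring, and $[H_\phi,T_d]=0$. Also, $T_d$
conserves the total numbers $N_\up$ and $N_\dn$.

Take $L$ prime and fix $N_\up,N_\dn$. At $U=0$, $H_\phi$ describes free fermions
with fluxes $\varphi_\up,\varphi_\dn$, which equal $\phi_\up,\phi_\dn$ up to a
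sign and a fixed shift. Its eigenvalues are
\[
2\,\mathrm{Im}\Big(e^{i\varphi_\up/L}\sum_{\zeta\in Z_\up}\zeta
+e^{i\varphi_\dn/L}\sum_{\zeta\in Z_\dn}\zeta\Big),
\]
where $Z_\up,Z_\dn$ are sets of $N_\up,N_\dn$ roots of unity of order dividing
$L$. For prime $L$ the only integer relations among these roots have all
coefficients equal. So distinct sets of the same size have distinct sums, and
the spectrum is simple for generic $\phi$. The discriminant of $H_\phi$ in this
sector is therefore a nonzero analytic function of $(U,\phi)$, and the spectrum
is simple on a dense set of parameters. On that set $T_d$ and $T_{d'}$ commute,
because both commute with $H_\phi$. By continuity they commute for every
$U\ne0$ and $\phi$. We now set $\phi=0$.

Let $A,B$ live on a fixed interval $I$, and let
$\cU_I=\prod_{x\in I}\bL'_x\bL_x$ be the circuit of two carriers, with $x$
increasing from right to left. On $\mathrm{End}(\cV\otimes\cV')$ define
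\[
\mathcal T_{A,B}(X)=\omega_I\big(B^*\,\cU_I(X\otimes A)\,\cU_I^*\big),
\]
where $\omega_I$ is the average over the sites of $I$. Let $\mathcal T$ be the
same map for a single site and $A=B=1$. Expanding in matrix units,
\begin{equation}\label{ring}
\omega\big(B^*\,T_{d'}T_d\,A\,(T_{d'}T_d)^*\big)
=\mathrm{Tr}\big(\mathcal T^{L-|I|}\,\mathcal T_{A,B}\big).
\end{equation}
Apply Lemma~\ref{forget} to the first carrier and then, by density, to the
second. It shows that $\hat\cU_{[1,m]}X$ converges to an observable of the chain
alone. Its average over the chain is $\mathcal T^mX$, and the total mean is
conserved. So $\mathcal T^m$ converges to the rank one map
$X\mapsto\omega(X)1$. As $L\to\infty$ through the primes, Eq.~(\ref{ring})
converges to
$\langle B,\hat\cU_IA\rangle=\langle B,\Theta^2\Phi_{d'}\Phi_dA\rangle$. Its left
side is symmetric in $d,d'$, and hence so is the limit.
\end{proof}

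\subsection{Short Components}
\begin{proof}[Proof of Lemma~\ref{short}]
A support of diameter at most $w$ lies in $[2,\infty)$ or in $(-\infty,w+1]$.
So it suffices to prove
\begin{equation}\label{ab}
\text{(a)}\quad\|E_{\ge2}\Phi^nj\|\le Cn^4d^{-2},\qquad\qquad
\text{(b)}\quad\|E_{\le w+1}\Phi^nj\|\le Cd^2\,2^{-p}.
\end{equation}
Since the circuits converge strongly, $\Phi^nj$ is the limit of $n$ circuits
with $n$ separate carriers. Given $y\ge1$, call the gate $R_x$ of the $i$-th
carrier \emph{early} if $-i\le x\le y+n-i$. The gates with $x<-i$ act trivially.
Those with $x>y+n-i$ commute with the early gates of later carriers, so they may
be performed last. They involve only the carriers and the sites $>y$.

\medskip\noindent\emph{Proof of (a).}
Take $y=1$. Let $\cU$ be the product of the $n(n+2)$ early gates and
$\mathsf A$ the average over the sites $\le1$. The remaining gates commute with
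$\mathsf A$, so $\|E_{\ge2}\Phi^nj\|=\|\mathsf A\,\hat\cU j\|$. Expand the gates
$F$ in $\alpha$. The Taylor remainder of second order is at most
$Cn^4\alpha^2$. The term of order zero is odd at the site $0$, so $\mathsf A$
annihilates it. A term of first order contains one commutator with some $h_x$,
which reverses the parities at $x$ and $x+1$. It survives only if $x=0$.

There are $n$ such terms. In each, the gates $W$ at negative sites act
trivially, and those at sites $\ge2$ may be performed last. So each has the norm
of
\begin{equation}\label{first}
\alpha\,\mathsf A\,\hat\cU_2\big[h_0,\hat\cU_1j\big],
\end{equation}
where $\cU_2\,\cU_1$ is a product of $2n$ gates $W_0,W_1$, two for each carrier.

For an observable $X$ put $|X|=\max_{i,a}\|[S^a_i,X]\|_\infty$, where
$\mathbf S_i$ is the spin of the $i$-th carrier. Rotation invariance gives
$[S^a,W]=-\frac12[\sigma^a,W]$, which has norm at most $1$. So all the
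observables that occur in the successive steps of Eq.~(\ref{first}) have
$\|X\|_\infty+|X|\le C$. Now $W$ is the sum of
$i\sqrt2\,\mathbf S\cdot\sigma/d$ and an operator on the site, and the operators
on the site may be moved cyclically under $\mathsf A$. Hence
\[
\|\mathsf A(WXW^*)-\mathsf A(X)\|_\infty\le\frac Cd\,|XW^*|\le\frac Cd .
\]
Remove the gates of $\cU_2$ one at a time, and use $\mathsf A[h_0,X]=0$. The
norm of (\ref{first}) is then at most $Cn|\alpha|/d$. Since $|\alpha|\le C/d$,
this proves (a).

\medskip\noindent\emph{Proof of (b).}
Take $y=w+1$. The projection $E_{\le w+1}$ does not see the gates that are
performed last. So we may replace each circuit by $W_bR_{b-1}\cdots R_a$, where
$I=[a,b]=[-n,w+n+1]$. Let $\Psi$ be conjugation with this circuit, followed by
the average over the carrier. It is a contraction, so the left side of (b) is at
most $\|\Psi^pj\|$.

All our maps commute with the simultaneous rotation of the chain and the
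carrier. We restrict them to the sector of total spin one, which contains $j$.
Let $\cN=\sum_{x\in I}\pi_x$, and let $\chi$ project on $\cN\le p$. An
observable of one site has spin at most one. So $\Lambda\le p+1$ on the range of
$\chi$. On this range define the truncated and weighted gates
\[
\tilde W_x=2^{\cN}\chi\hat W_x\chi\,2^{-\cN},\qquad
\tilde F_x=2^{\cN}\chi\hat F_x\chi\,2^{-\cN}.
\]
We compare them with the contractions $W_x^0=1-\pi_x+\pi_x\hat W_x\pi_x$, which
commute with every $\pi_{x'}$. By Eq.~(\ref{small}) for $W$ and $W^*$,
\[
\tilde W_x=W_x^0+\epsilon_x^++\epsilon_x^-+\epsilon_x^0,\qquad
\tilde F_x=1+\epsilon_x^F,
\]
where
\[
\epsilon_x^+=\pi_x\epsilon_x^+,\qquad\epsilon_x^-=\epsilon_x^-\pi_x,\qquad
(1-\pi_x)(1-\pi_{x+1})\epsilon_x^F=0,
\]
\[
\|\epsilon_x^\pm\|\le Cp/d,\qquad\|\epsilon_x^0\|\le Cp^2/d^2,\qquad
\|\epsilon_x^F\|\le C/d .
\]

Let $\tilde\cU$ be an initial segment of the weighted circuit, and $\cU^0$ the
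corresponding product of the $W_x^0$. Let $\mathsf m$ be the largest norm of
such a segment $\tilde\cU$. For a unit vector $B$, expand
$(\tilde\cU-\cU^0)B$ by Duhamel's formula, with weighted gates before each
$\epsilon$ and gates $W^0$ after it. Put $\eta=p^{3/2}\sqrt{|I|}/d$. On the
range of $\chi$ we have $\sum_x\|\pi_xB\|^2\le p$ and, by duality,
\[
\Big\|\sum_x\pi_xY_x\Big\|^2\le p\sum_x\|Y_x\|^2 .
\]
By the last inequality, the terms with $\epsilon_x^+$, $\pi_x\epsilon_x^F$ and
$(1-\pi_x)\epsilon_x^F$ sum to at most $C\mathsf m\eta$. The only gate before
$\tilde W_x$ that fails to commute with $\pi_x$ is $\tilde F_{x-1}$. So the term
with $\epsilon_x^-$ is at most $C\mathsf m(p/d)(\|\pi_xB\|+1/d)$, and these
terms sum to at most $C\mathsf m(\eta+\eta^2)$. The terms with $\epsilon_x^0$
sum to at most $C\mathsf m\eta^2$. Since $\eta\le C_1^{-1/2}$, for large $C_1$
we obtain
\begin{equation}\label{duhamel}
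\mathsf m\le2,\qquad\|\tilde\cU-\cU^0\|\le\tfrac1{12}.
\end{equation}

Next we bound the full product $\cU^0$, followed by the average over the
carrier. It preserves supports. So let $B$ have a given support $Z$, with
$|Z|\le p$, and let it be trivial on the carrier. Then $\cU^0B$ is the component
with support $Z$ of $\hat{\mathcal W}B$, where $\mathcal W$ is the ordered
product of the $W_x$, $x\in Z$. The normalized trace on $V$ is the uniform
average over the coherent states $|\bn\rangle$, $\bn\in\mathbb S^2$, and
\begin{equation}\label{coherent}
\big\|(2S^a/d-\bn^a)|\bn\rangle\big\|\le Cd^{-1/2}.
\end{equation}
Let $r_{\bn}=\prod_{x\in Z}e^{i\pi\bn\cdot\sigma_x/4}$. Replacing one gate at a
time,
\[
\mathcal W^*|\bn\rangle=|\bn\rangle\otimes r_{\bn}^*+\xi,\qquad
\|\xi\|_\infty\le Cp\,d^{-1/2}.
\]
Insert this in $\langle\bn|\mathcal WB\mathcal W^*|\bn\rangle$. The density
matrix commutes with all the gates and can be absorbed in $B$, so we may compute
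with Hilbert--Schmidt norms. The terms linear in $\xi$ are at most
$\|\xi\|_\infty\|B\|$ each, and the quadratic term is at most
$\sqrt d\,\|\xi\|_\infty^2\|B\|$. Thus
\[
\big\|\langle\bn|\mathcal WB\mathcal W^*|\bn\rangle-r_{\bn}Br_{\bn}^*\big\|
\le Cp^2d^{-1/2}\|B\|\le C\,C_1^{-1/4}\|B\| .
\]
The operator $r_{\bn}$ is a rotation by a right angle. On spin one its average
over $\bn$ is $\frac13(1+2\cos\frac\pi2)=\frac13$. With Eq.~(\ref{duhamel}) we
conclude that, for large $C_1$, the truncated and weighted version of $\Psi$ has
norm at most $\frac12$.

Since $\|2^{\cN}j\|\le4$, the truncated evolution of $j$ has weighted norm at
most $4\cdot2^{-k}$ after $k$ passages, and at most twice that during the next
one. A gate changes $\cN$ by at most one. So a truncation removes at most the
norm of the component with $\cN=p$, which is at most $2^{-p}$ times the weighted
norm. The exact gates are contractions, and there are fewer than $2|I|$ of them
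in a passage. Summing the errors, $\|\Psi^pj\|\le C|I|\,2^{-p}$. This proves
(b).
\end{proof}

\section{The Rate of Spreading from Below}

Eq.~(\ref{commutator}) has a second use. It says that $g_d$ changes slowly. If
the current has a large overlap with $g_d$, then it cannot average out quickly.

\begin{lemma}\label{overlap}
For large $d$ and $|k|\le c\,d^{-2}$,
\[
\Big|\sum_xe^{ikx}\langle j_x,g_d\rangle\Big|\ge c\,d .
\]
\end{lemma}
\begin{proof}
By parity $\langle j_x,\sigma_0^3\rangle=0$ for all $x$, and
$\langle j_x,g\rangle=0$ for $x<0$. For $x\ge0$ let $Z_x$ be the average of
$\hat R_{x-1}\cdots\hat R_0(2S^3+\sigma_0^3)$ over the sites $<x$. Then
\[
\langle j_x,g\rangle=\langle j_x,\hat R_{x+1}\hat R_xZ_x\rangle .
\]
The observable $Z_x$ lives on the carrier and the site $x$. It is self-adjoint
and even, and it is the third component of a vector. So $Z_x=z_xS^3+Z_x'$, with
$z_x$ real and $Z_x'=\pi_xZ_x'$. Eq.~(\ref{small}) and $\|S^3\|\ge cd$ give
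\[
\big|z_{x+1}-(1-2\nu d^{-2})z_x\big|\le C\|Z_x'\|/d .
\]
The gate $F_x$ moves an even observable entirely from $x$ to $x+1$ only at
second order in $\alpha$. Hence
\[
\|Z_{x+1}'\|\le Cd^{-2}\big(|z_x|+\|Z_x'\|\big).
\]
By induction, $z_1=2+O(d^{-1})$ and, for $x\ge1$,
\begin{equation}\label{z}
z_{x+1}/z_x=1-2\nu d^{-2}+O(d^{-3}),\qquad\|Z_x'\|\le Cz_xd^{-2}.
\end{equation}

It remains to compute $\langle j,\hat R_1\hat R_0S^3\rangle$. Conservation of
spin gives $\hat W_0S^3=S^3+\frac12(\sigma_0^3-\hat W_0\sigma_0^3)$. Only the
part that is odd at the site $0$ contributes, so
\[
\langle j,\hat R_1\hat R_0S^3\rangle
=\frac\alpha2\,\big\langle j,\hat W_1\big(-i[h_0,\sigma_0^3-\hat W_0\sigma_0^3]\big)
\big\rangle+O(d^{-2}).
\]
By Eq.~(\ref{coherent}), as $d\to\infty$ we may replace $W_x$ by
$e^{i\pi\bn\cdot\sigma_x/4}$ in the last inner product and average over $\bn$.
Let $\varrho=(1+i\bn\cdot\tau)/\sqrt2$, and for a $2\times2$ matrix $T$ let
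$j\{T\}=-(c_0^\dagger Tc_1+c_1^\dagger T^*c_0)$. After the replacement the
commutator is $j\{\tau^3-\varrho\tau^3\varrho^*\}$, and the gate at site $1$
multiplies the matrix on the right by $\varrho^*$. Also
$\langle j\{T\},j\{T'\}\rangle=\nu\,\mathrm{Re\,tr}(T^*T')$. So the inner
product tends to
\[
\nu\int\mathrm{Re\,tr}\big(\varrho^*-\tau^3\varrho\,\tau^3\varrho^{*2}\big)\,d\bn
=\nu\int\sqrt2\,\big(2-2(\bn^3)^2\big)\,d\bn=\frac{4\sqrt2}3\,\nu .
\]
Thus $\langle j,g\rangle=O(1)$ and, uniformly in $x\ge1$,
\[
\langle j_x,g\rangle=\frac{4\nu}{3Ud}\,z_x\,\big(1+o(1)\big).
\]
By Eq.~(\ref{z}), $|\sum_x\langle j_x,g\rangle|\ge cd$ and
$\sum_xx\,|\langle j_x,g\rangle|\le Cd^3$. The lemma follows.
\end{proof}

\begin{proposition}\label{lower}
For large $d$, $|k|\le c\,d^{-2}$ and all $t>0$,
\begin{equation}\label{low}
c\,d\le\frac{Cd^2}t\sqrt{m(k,t)}+8\int_0^t\frac{m(k,s)}{s^2}\,ds .
\end{equation}
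\end{proposition}
\begin{proof}
Write $\delta=i\mathcal L$. Let $f$ be finitely supported with $\|f\|_2=1$, and
let $\Sigma_f$ be the spectral measure of $j[f]$ for $\mathcal L$. Put
\[
\psi(\lambda)=\frac1{t\lambda}\int_0^t(1-e^{-is\lambda})\,ds,\qquad
|\psi(\lambda)|\le2\min(t,1/|\lambda|).
\]
By Eq.~(\ref{commutator}),
\[
\langle j[f],g[f]\rangle-\frac1t\langle J(t)[f],g[f]\rangle
=\langle j[f],\psi(\mathcal L)\mathcal Lg[f]\rangle
=-i\,\langle j[f],\psi(\mathcal L)(1-\Phi)j[f]\rangle .
\]
Since $\Phi$ is unitary and commutes with $\mathcal L$, the modulus of the right
side is at most
\[
2\int|\psi|\,d\Sigma_f\le4\int_0^t\Sigma_f\big([-1/s,1/s]\big)\,ds .
\]
Moreover,
\begin{equation}\label{fejer}
\|J(s)[f]\|^2=\int\frac{4\sin^2(s\lambda/2)}{\lambda^2}\,d\Sigma_f(\lambda)
\ge\frac{s^2}2\,\Sigma_f\big([-1/s,1/s]\big).
\end{equation}
Let $f$ be a normalized plane wave of wave number $k$ on an interval whose
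length tends to infinity. Then $\|J(s)[f]\|^2\to m(k,s)$, and this is dominated
by $Cs^2$. By Lemma~\ref{overlap}, the limit of $|\langle j[f],g[f]\rangle|$ is
at least $cd$. Finally $\|g[f]\|\le Cd^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Eq.~(\ref{up}), $m(k,s)\le s^{4/3}\cE_0^2$ for all $k$ and all $s\le t$. So
the last term in Eq.~(\ref{low}) is at most $24\,t^{1/3}\cE_0^2$. Choose $d$ to
be a large constant times $t^{1/3}\cE_0^2$, so that this term is at most half
the left side. We get
\[
c\,t^{4/3}\cE_0^{-4}\le m(k,t)\le t^{4/3}\cE_0^2,
\qquad|k|\le c\,t^{-2/3}\cE_0^{-4}.
\]
By Eq.~(\ref{mk}) this proves the bounds on (\ref{structure}) and, at $k=0$, on
the second moment. Integrating Eq.~(\ref{mk}),
\[
\nu\sum_x|x|\,\cC(x,t)=\frac1{2\pi}\int_{-\pi}^\pi m(k,t)\,dk=\|J(t)\|^2 .
\]
This is at least $c\,t^{2/3}\cE_0^{-8}$. It is at most $Ct^{2/3}\cE_0$, because
$m(k,t)\le\min(t^{4/3}\cE_0^2,Ck^{-2})$. So $K=9K_0$ will do. Finally, if
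$m(0,t)=o(t^{4/3})$, then Eq.~(\ref{low}) with $k=0$ and
$d=\lceil t^{1/3}\rceil$ reads $cd\le o(d)$, which is false.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cond}]
Eq.~(\ref{fejer}) holds also with $m(0,s)$ on the left and $\Sigma$ in place of
$\Sigma_f$. It gives $\Sigma([-\lambda,\lambda])\le\lambda^{2/3-o(1)}$. Summing
this bound over dyadic shells,
\[
m(0,t)\le t^2\,\Sigma([-\lambda,\lambda])
+4\int_{|\lambda'|>\lambda}\frac{d\Sigma(\lambda')}{\lambda'^2}
\le t^2\,\Sigma([-\lambda,\lambda])+\lambda^{-4/3-o(1)} .
\]
Take $t=\lambda^{-1-\varepsilon}$. By Theorem~\ref{main} the left side dominates
the last term. Hence
$\Sigma([-\lambda,\lambda])\ge\lambda^{2(1+\varepsilon)/3+o(1)}$ for every
$\varepsilon>0$.
\end{proof}

\end{document}
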